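\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Moser--Trudinger inequality without curvature bounds]{Moser--Trudinger inequality and volume of balls without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Moser--Trudinger inequality with the optimal exponent on every complete Riemannian manifold of positive injectivity radius, with no assumption on the curvature. The same method proves the conjecture of Berger and Croke that the hemisphere has the least volume among balls of a given radius not exceeding half the injectivity radius. It also shows that a complete simply connected manifold without conjugate points has at least Euclidean volume growth, with equality only if it is flat.
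\end{abstract}

\maketitle
\noindent MSC2020 Classification: {\em 46E35, 53C20, 53C65.}\\
Keywords: {\em Moser--Trudinger inequality, injectivity radius, conjugate points, volume comparison.}

\section{Introduction}

This article concerns the limiting Sobolev embedding on a complete Riemannian manifold $(M,g)$ of dimension $n\ge2$. We ask how much must be known about $M$ for this embedding to hold with the Euclidean constant, and we show that a lower bound on the injectivity radius $\inj(M)$ is enough.

If $\Omega\subset\R^n$ is a bounded domain, functions in $W^{1,n}_0(\Omega)$ need not be bounded, but they are exponentially integrable by the work of Poho\v{z}aev \cite{Po} and Trudinger \cite{Tr}. Moser \cite{Mo} found the sharp statement: with $\omega_{n-1}$ the volume of $\S^{n-1}$,
\begin{equation}\label{moser}
\int_\Omega e^{\alpha_n|u|^{\frac n{n-1}}}dx\le C(n)|\Omega|\quad\text{if }\int_\Omega|\nabla u|^ndx\le1,\qquad \alpha_n=n\,\omega_{n-1}^{\frac1{n-1}},
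\end{equation}
and $\alpha_n$ cannot be increased. Adams \cite{A} obtained the analogous result for $W^{k,n/k}_0(\Omega)$. Fontana \cite{F} showed that the same exponents are optimal on every compact manifold.

When the volume is infinite, the exponential is replaced by
$$E_{n-1}(x)=e^x-\sum_{i=0}^{n-2}\frac{x^i}{i!},$$
and the geometry at infinity matters. Two kinds of hypotheses have been used. The first is an upper bound on the sectional curvature. The hyperbolic plane was treated by Mancini and Sandeep \cite{MS}, and Hadamard manifolds by Yang, Su and Kong \cite{YSK}. Bertrand and Sandeep \cite{BS} proved Adams' inequality of every order on pinched Hadamard manifolds, deriving the necessary estimates on the Green function from comparison theorems. Recent work on the Cartan--Hadamard conjecture \cite{CGW,OAI,ADNR} makes Euclidean symmetrization available on Hadamard manifolds.

The second kind of hypothesis is a lower bound on the Ricci curvature, together with $\inj(M)>0$. In this setting Yang \cite{Ya} obtained all exponents below $\alpha_n$, and he showed that some non-collapsing condition is necessary. For the exponent $\alpha_n$ itself we refer to Li and Lu \cite{LiLu} and to Morpurgo and Qin \cite{MQ}, who also treat the second order inequality.

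All these results on noncompact manifolds use a curvature bound. Our first theorem removes it. Let $\lambda_1(M)\ge0$ be the infimum of $\int_M|\nabla_gu|^nd\mu_g\big/\int_M|u|^nd\mu_g$ over nonzero $u$ in the space $\mathrm{Lip}_c(M)$ of compactly supported Lipschitz functions.

\begin{thm}\label{theorem1}
Let $(M,g)$ be a complete manifold of dimension $n\ge2$ with $\inj(M)\ge i_0>0$, and let $\lambda\ge0$ satisfy $\Lambda:=\lambda+\lambda_1(M)>0$. Then
\begin{equation}\label{main}
\sup_{u\in \mathrm{Lip}_c(M),\ \int_M(|\nabla_gu|^n+\lambda|u|^n)d\mu_g\le1}\ \int_ME_{n-1}\big(\beta|u|^{\frac n{n-1}}\big)\,d\mu_g<\infty
\end{equation}
if and only if $\beta\le\alpha_n$. For $\beta=\alpha_n$ the supremum is bounded in terms of $n$, $i_0$ and $\Lambda$ only.
\end{thm}

If $\Lambda=0$, the supremum is infinite for every $\beta>0$, because $E_{n-1}(x)\ge x^{n-1}/(n-1)!$. Recall that $\inj(M)=\infty$ means that $M$ is simply connected and has no conjugate points. For these manifolds we obtain \eqref{moser} on all bounded domains, with a constant depending only on $n$ (Theorem \ref{local}). This does not follow from Euclidean symmetrization. Such a manifold may contain a ball of positive curvature \cite{Gu}, and after rescaling, the Euclidean isoperimetric inequality then fails by a fixed factor at any prescribed volume.

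The tool which replaces the comparison theorems also gives two sharp estimates on the volume of balls. Berger \cite{Be} proved that the round sphere has the least volume among compact manifolds of given injectivity radius. The local version of this statement is a conjecture going back to Berger and Croke; see the survey \cite{CK}. Croke proved it with a non-sharp constant \cite{C80}, and with the sharp constant on average over the centre \cite{C84}. To our knowledge the sharp volume bound was open even for surfaces; see \cite{C09}.

\begin{thm}\label{theorem2}
Let $(M,g)$ be a complete manifold of dimension $n\ge2$, let $x\in M$, and let $0<R<\infty$ with $R\le\inj(M)/2$. Then
$$\mu_g(B(x,R))\ge\frac{\omega_n}2\Big(\frac{2R}\pi\Big)^n,\qquad \Hn(\partial B(x,R))\ge\omega_{n-1}\Big(\frac{2R}\pi\Big)^{n-1}.$$
Equality holds in either estimate if and only if $B(x,R)$ is isometric to a hemisphere of the round sphere of radius $2R/\pi$.
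\end{thm}

The next result was proved by Croke \cite{C92} for universal covers of compact manifolds, and by Bangert and Emmerich \cite{BE} for $n=2$. As far as we know, the general case was open for all $n\ge3$.

\begin{thm}\label{theorem3}
Let $(M,g)$ be a complete simply connected manifold of dimension $n\ge2$ without conjugate points. Then for every $x\in M$,
$$\liminf_{R\to\infty}\frac{n\,\mu_g(B(x,R))}{\omega_{n-1}R^n}\ge1,$$
with equality if and only if $(M,g)$ is isometric to $\R^n$.
\end{thm}

The three theorems rest on one observation. Order the geodesics according to how far they penetrate into the superlevel sets of a function. The deepest ones must cross every lower level twice. By the invariance of the Liouville measure, they then spend at least as much time near that level as they would in a rotationally symmetric manifold whose levels have the same areas. For Theorem \ref{theorem1} we combine this with an inequality for the X-ray transform, which is a weighted form of the argument of Berger and Kazdan \cite{BK} and of Croke \cite{C80}. For Theorems \ref{theorem2} and \ref{theorem3} we combine it with the triangle inequality, and obtain a monotonicity formula. The idea of extracting geometric inequalities from constraints on the measure of chords is also central in Kloeckner and Kuperberg \cite{KK}. Our method is of first order: we do not know whether Adams' inequality of order $k\ge2$ holds with the sharp exponent under the sole assumption $\inj(M)>0$.

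The article has four sections. Section 2 fixes the notation and recalls known results. Section 3 contains the estimates along geodesics, and the main theorems are proved in Section 4.

\section{Notation and Preliminaries}

For the Riemannian geometry used here, including Santal\'o's formula, we refer to \cite{Ch}.

\subsection{Notation}
Manifolds are smooth, connected, complete and without boundary. We write $d_g$ for the distance, $\mu_g$ for the Riemannian measure, $\Hn$ for the Hausdorff measure and $B(x,R)$ for the open ball. The unit tangent bundle over an open set $\Omega$ is $S\Omega$. It carries the Liouville measure $dv$, and we use the same symbol for the standard measure on a unit sphere. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$.

Let $\omega_k$ be the volume of $\S^k$ and let $b$ be the volume of the unit ball of $\R^{n-1}$. We put
$$\omega=\omega_{n-1},\qquad I=\int_0^{\pi/2}\sin^{n-1}x\,dx,\qquad p=\frac{n+1}2,\qquad n'=\frac n{n-1}.$$
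Wallis' formula gives
\begin{equation}\label{wallis}
\frac{\omega_n}2=\omega I=\pi b,\qquad (n-1)\int_0^1z^{n-2}\sqrt{1-z^2}\,dz=\frac\pi{2nI}.
\end{equation}
If $\theta$ is the angle between $v\in\S^{n-1}$ and a fixed axis, and $0\le\zeta\le1$, then
\begin{equation}\label{cap}
\int_{\{\sin\theta\le\zeta\}}|\cos\theta|\,dv=2b\,\zeta^{n-1},\qquad \int_{\{\sin\theta\le\zeta\}}dv=2(n-1)b\int_0^\zeta\frac{z^{n-2}dz}{\sqrt{1-z^2}}.
\end{equation}

\subsection{Some results on geodesics}
We use three families $\Gamma$ of oriented unit speed geodesics in an open set $\Omega\subset M$, each with a measure $\nu$.

\begin{itemize}
\item[(A)] \emph{Segments.} Here $0<L<\inj(M)$ and $\Omega=M$. The family consists of all geodesics $\gamma:[0,L]\to M$. It is identified with $SM$ through $\dot\gamma(0)$, and $d\nu=dv/L$.
\item[(B)] \emph{Chords.} Here $\Omega=B(x,R)$ with $R\le\inj(M)/2$ finite, and $\Gamma$ consists of the maximal geodesic arcs in $\Omega$. They have length at most $2R$, since a longer arc would contain a minimizing arc of length $2R$ with both ends in $\Omega$. Up to a null set they are parametrized by the inward unit vectors on $\partial\Omega$, and $\nu$ is Santal\'o's measure. Its total mass is $b\,\Hn(\partial\Omega)$.
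\item[(C)] \emph{Lines.} Here $\inj(M)=\infty$ and $\Omega=M$. All geodesics are minimizing, so the geodesic flow acts freely and properly on $SM$. The family is the space of orbits, and $\nu$ is the quotient of the Liouville measure.
\end{itemize}

In each case $\nu$ has no atoms, and the geodesics meeting a compact subset of $\Omega$ have finite measure. The invariance of the Liouville measure gives Santal\'o's formula
\begin{equation}\label{santalo}
\int_\Gamma\int_\gamma W(\dot\gamma(s))\,ds\,d\nu(\gamma)=\int_{S\Omega}W\,dv
\end{equation}
for all Borel $W\ge0$. Hence a measurable set $G\subset\Gamma$ has a \emph{density} $\chi:S\Omega\to[0,1]$, defined by
\begin{equation}\label{density}
\int_G\int_\gamma W(\dot\gamma(s))\,ds\,d\nu(\gamma)=\int_{S\Omega}W\chi\,dv.
\end{equation}
In cases (B) and (C), $\chi$ is the indicator function of the vectors tangent to geodesics of $G$. It is therefore invariant under the geodesic flow in $\Omega$.

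Write $d\mu_g=J(v,r)\,dr\,dv$ in polar coordinates about the base point of $v$. The next two lemmas are due to Berger and Kazdan \cite{BK}. We include their short proofs.

\begin{lem}\label{berger}
Let $\gamma$ be a unit speed geodesic defined on a compact interval of length less than $\inj(M)$. There is a positive continuous function $\beta$ on this interval such that
$$J(\dot\gamma(s),s'-s)^{\frac1{n-1}}\ge\beta(s)\beta(s')\int_s^{s'}\beta^{-2}\qquad\text{for }s<s'.$$
\end{lem}

\begin{proof}
In a parallel orthonormal frame of $\dot\gamma^\perp$, let $Y$ be the matrix solution of the Jacobi equation that vanishes slightly before the interval, with derivative the identity there. It is invertible on the interval, and $Y^TY'$ is symmetric. The solution that vanishes at $s$ with derivative the identity is therefore
$$s'\mapsto Y(s')\Big(\int_s^{s'}(Y^TY)^{-1}\Big)Y(s)^T.$$
Its determinant is $J(\dot\gamma(s),s'-s)$. Minkowski's determinant inequality gives the claim with $\beta=|\det Y|^{1/(n-1)}$.
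\end{proof}

\begin{lem}\label{kazdan}
If $\phi$ is positive and continuous on $[0,\pi]$, then
$$\iint_{0<x<y<\pi}\Big(\phi(x)\phi(y)\int_x^y\phi^{-2}\Big)^{n-1}dx\,dy\ge\pi I.$$
\end{lem}

\begin{proof}
Write $\phi(x)=e^{w(x)}\sin x$, so that $w$ is integrable. Let $\bar w(x,y)$ be the mean of $w$ for the probability measure $\frac{\sin x\sin y}{\sin(y-x)}\frac{dz}{\sin^2z}$ on $[x,y]$. By Jensen's inequality and $e^t\ge1+t$, the integrand is at least
$$\sin^{n-1}(y-x)\,\big[1+(n-1)\big(w(x)+w(y)-2\bar w(x,y)\big)\big].$$
The integral of $\sin^{n-1}(y-x)$ is $\pi I$, so it suffices to show that the remaining terms cancel. The integral of $\sin^{n-1}(y-x)(w(x)+w(y))$ is $2I\int_0^\pi w$. The integral of $\sin^{n-1}(y-x)\bar w(x,y)$ is $\int_0^\pi w(z)A(z)\sin^{-2}z\,dz$, where
$$A(z)=\int_0^z\int_z^\pi\sin^{n-2}(y-x)\sin x\sin y\,dy\,dx.$$
Differentiating, and substituting $y=x+\pi$ in one of the two terms, we find
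$$A'(z)=\sin z\int_z^{z+\pi}\sin^{n-2}(y-z)\sin y\,dy=2I\sin z\cos z.$$
Thus $A(z)=I\sin^2z$, which gives the cancellation.
\end{proof}

\subsection{Level sets and Moser's lemma}
Let $\Gamma$ be one of the three families. Let $u:\Omega\to\R$ be Lipschitz, and let $t_0\in[-\infty,\infty)$ be such that $\{u\ge t\}$ is compact for every $t>t_0$. For $t_0<t<\max u$ we set
$$V(t)=\mu_g(\{u>t\}),\qquad P(t)=\Hn(\{u=t\})=\omega f(t)^{n-1},$$
the last equality being the definition of $f$. We also set
$$\delta(t)=\Big(\frac{V(t)}{bL}\Big)^{\frac1{n-1}}\ \text{ in case (A)},\qquad\delta(t)=0\ \text{ in cases (B) and (C)}.$$

By the coarea formula, for almost every $t$ the area $P(t)$ is finite, and $\nabla_gu$ exists and is nonzero $\Hn$-almost everywhere on $\{u=t\}$. Let $\theta$ be the angle between a unit vector and $\nabla_gu$. Let $\Sigma_t$ be the set of all unit vectors of $M$ based on $\{u=t\}$, with the measure $dv\,d\Hn$.

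Take $W(v)=\psi(u)|du(v)|$ in \eqref{density}, with $\psi\ge0$ arbitrary. The area formula on the left and the coarea formula on the right give Crofton's formula
\begin{equation}\label{crofton}
\int_G\#\{s:u(\gamma(s))=t\}\,d\nu(\gamma)=\int_{\Sigma_t}\chi\,|\cos\theta|\qquad\text{for a.e. }t.
\end{equation}

When $P(t)>0$, we define $h(t)$ by
\begin{equation}\label{hdef}
\int_{\{u=t\}}|\nabla_gu|^{n-1}d\Hn=\omega\,h(t)^{1-n}.
\end{equation}
Since $\int_{\{u=t\}}|\nabla_gu|^{-1}d\Hn\le|V'(t)|$ for almost every $t$, H\"older's inequality gives
\begin{equation}\label{hV}
\omega f(t)^nh(t)\le|V'(t)|\qquad\text{for a.e. such }t.
\end{equation}

Finally, we need the one-dimensional lemma of Moser \cite{Mo}.

\begin{lem}\label{moserlemma}
If $\phi:[0,\infty)\to\R$ is nondecreasing and locally absolutely continuous, $\phi(0)=0$ and $\int_0^\infty(\phi')^n\le1$, then $\int_0^\infty e^{\phi(x)^{n'}-x}dx\le C$.
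\end{lem}

\section{X-ray transform}

We first describe the Euclidean situation. We then state the estimates that remain true without any information on the curvature.

\subsection{X-ray transform: Definition and Model case}

\begin{defi}
The X-ray transform of a Borel function $\varphi:\Omega\to[0,\infty]$ is the function on $\Gamma$ given by $X\varphi(\gamma)=\int_\gamma\varphi(\gamma(s))\,ds$.
\end{defi}

In $\R^n$, the lines at distance at most $\rho$ from the origin have measure $\omega b\rho^{n-1}$. They cross the sphere of radius $r$ in exactly those directions for which $r\sin\theta\le\rho$. For $\varphi(y)=(a^2+|y|^2)^{-1}$, the value of $X\varphi$ on a line at distance $\rho$ from the origin is $\pi(a^2+\rho^2)^{-1/2}$. These facts guide the choices made below.

\subsection{X-ray transform: Estimates}
The first theorem compares the level sets of an arbitrary function with the spheres of a rotationally symmetric model.

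\begin{thm}\label{comparison}
Let $\Gamma$, $u$ and $t_0$ be as in Section 2.3. For every $\rho>0$ there is a set $\Gamma_\rho\subset\Gamma$ with $\nu(\Gamma_\rho)\le\omega b\rho^{n-1}$ whose density $\chi_\rho$ satisfies
\begin{equation}\label{comp}
\int_{\Sigma_t}\chi_\rho\ \ge\ P(t)\,\big|\{v\in\S^{n-1}:f(t)\sin\theta+\delta(t)\le\rho\}\big|
\end{equation}
for almost every $t\in(t_0,\max u)$. In cases {\rm(B)} and {\rm(C)}, for almost every $t$ at which equality holds, $\chi_\rho$ agrees almost everywhere on $\Sigma_t$ with the indicator function of $\{f(t)\sin\theta\le\rho\}$.
\end{thm}

The next estimate is an equality for the Euclidean functions $\varphi$ above. In $\R^n$ it is a case of the sharp $k$-plane inequality of Drouot \cite{Dr}. For the function $\varphi=1$ on the chords of a domain, the corresponding inequality is the one used in \cite{C80}.

\begin{thm}\label{xray}
In cases {\rm(A)} and {\rm(C)}, every Borel function $\varphi\ge0$ satisfies
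\begin{equation}\label{xr}
\int_\Gamma(X\varphi)^{n+1}d\nu\le\frac{\pi^n}I\Big(\int_M\varphi^p\,d\mu_g\Big)^2.
\end{equation}
\end{thm}

Together these theorems give a relation between the area and the $n$-energy of level sets. Put
\begin{equation}\label{kappa}
\kappa(y)=\frac{y^n}{(1+y^2)^p},\qquad\text{so that}\qquad\kappa(y)\le\min(y^n,y^{-1}),\quad\int_0^\infty\kappa(y)\frac{dy}y=I.
\end{equation}

\begin{thm}\label{key}
There is $\varepsilon_0=\varepsilon_0(n)>0$ with the following property. In case {\rm(A)}, let $u\in\mathrm{Lip}_c(M)$ be nonnegative with $0<\mu_g(\{u>0\})\le\varepsilon_0L^n$, and take $t_0=0$. Then
\begin{equation}\label{isop}
f(t)\ge c\,V(t)^{1/n}\qquad\text{for a.e. }t\in(0,\max u),
\end{equation}
and for every $a>0$,
\begin{equation}\label{keyineq}
\int_0^{\max u}\kappa\Big(\frac{f(t)}a\Big)\Big(1+\frac{\delta(t)}a\Big)^{-\frac{n(n+1)}{n-1}}h(t)\,dt\le I.
\end{equation}
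\end{thm}

\subsection{Proofs of Theorems}\

\medskip\noindent{\bf Proof of Theorem \ref{comparison}.}
Let $D(\gamma)$ be the supremum of $u$ on $\gamma$, and let $m=\omega b\rho^{n-1}$. If $\nu(\{D>t_0\})\le m$, put $\Gamma_\rho=\{D>t_0\}$ and $T=t_0$. Otherwise let $T>t_0$ be the least number with $\nu(\{D>T\})\le m$. Then $\nu(\{D\ge T\})\ge m$, and since $\nu$ has no atoms we can choose
$$\{D>T\}\subset\Gamma_\rho\subset\{D\ge T\},\qquad\nu(\Gamma_\rho)=m.$$

\smallskip\noindent{\it Case 1: $t>T$.}
Every geodesic meeting $\{u>T\}$ belongs to $\Gamma_\rho$. So $\chi_\rho=1$ almost everywhere on $\Sigma_t$, for almost every $t>T$. This gives \eqref{comp} and the statement about equality.

\smallskip\noindent{\it Case 2: $t_0<t<T$.}
Every $\gamma\in\Gamma_\rho$ enters $\{u>t\}$. In cases (B) and (C) it leaves this set in both directions, so $u\circ\gamma$ takes the value $t$ at least twice. In case (A) we lose at most one of these crossings for each endpoint lying in $\{u>t\}$. The segments that start in this set have measure $\omega V(t)/L$, and so do those that end in it. By \eqref{crofton}, in all three cases,
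$$\int_{\Sigma_t}\chi_\rho|\cos\theta|\ge2\omega b\big(\rho^{n-1}-\delta(t)^{n-1}\big)\qquad\text{for a.e. }t.$$
We may assume that $\rho>\delta(t)$ and $P(t)>0$, since otherwise the right side of \eqref{comp} vanishes. Put $\zeta=(\rho-\delta(t))/f(t)$. As $\rho^{n-1}-\delta^{n-1}\ge(\rho-\delta)^{n-1}$, we get
\begin{equation}\label{flux}
\int_{\Sigma_t}\chi_\rho|\cos\theta|\ge2b\,\zeta^{n-1}P(t).
\end{equation}
If $\zeta\ge1$, then \eqref{cap} and \eqref{flux} force $\chi_\rho=1$ almost everywhere on $\Sigma_t$. If $\zeta<1$, let $\bar\chi$ be the indicator function of $\{\sin\theta\le\zeta\}$. We have pointwise
$$(\chi_\rho-\bar\chi)\big(\sqrt{1-\zeta^2}-|\cos\theta|\big)\ge0.$$
Therefore, by \eqref{cap} and \eqref{flux},
$$\sqrt{1-\zeta^2}\int_{\Sigma_t}(\chi_\rho-\bar\chi)\ge\int_{\Sigma_t}(\chi_\rho-\bar\chi)|\cos\theta|\ge0.$$
This is \eqref{comp}. If equality holds, the pointwise inequality is an equality almost everywhere, and hence $\chi_\rho=\bar\chi$ almost everywhere. \qed

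\medskip\noindent{\bf Proof of Theorem \ref{xray}.}
Fix $\gamma\in\Gamma$ and write $\varphi(s)$ for $\varphi(\gamma(s))$. We claim that
\begin{equation}\label{oneline}
\iint_{s<s'}\varphi(s)^p\varphi(s')^pJ(\dot\gamma(s),s'-s)\,ds\,ds'\ge\frac I{\pi^n}\Big(\int\varphi(s)\,ds\Big)^{n+1}.
\end{equation}
By monotone convergence we may assume that the interval is compact and that $\varphi$ is bounded. Both sides are then continuous on $L^p$, so we may also assume that $\varphi(s)$ is positive and continuous.

Let $Z=\pi^{-1}\int\varphi\,ds$, and introduce the variable $x\in[0,\pi]$ with $dx=\varphi\,ds/Z$. With $\beta$ as in Lemma \ref{berger}, put $\phi=\beta\sqrt\varphi$, so that $\beta^{-2}ds=Z\phi^{-2}dx$. Since $p-1=(n-1)/2$, the left side of \eqref{oneline} is at least
$$Z^{n+1}\iint_{0<x<y<\pi}\Big(\phi(x)\phi(y)\int_x^y\phi^{-2}\Big)^{n-1}dx\,dy.$$
The claim follows from Lemma \ref{kazdan}.

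Now integrate \eqref{oneline} over $\Gamma$, with the convention $L=\infty$ in case (C). By \eqref{santalo}, the integral of the left side is at most
$$\int_M\varphi(y)^p\int_{S_yM}\int_0^L\varphi(\exp_yrv)^pJ(v,r)\,dr\,dv\,d\mu_g(y).$$
The map $\exp_y$ is injective on the ball of radius $L$, so this is at most $(\int_M\varphi^pd\mu_g)^2$. \qed

\medskip\noindent{\bf Proof of Theorem \ref{key}.}

\smallskip\noindent{\it Step 1: Proof of \eqref{isop}.}
This is Croke's argument. Let $\varphi$ be the indicator function of $\{u>t\}$. A segment meeting this set either starts in it or meets $\{u=t\}$. By \eqref{crofton} with $G=\Gamma$, for almost every $t$ such segments have measure at most $2bP+\omega V/L$. By \eqref{santalo}, H\"older's inequality and \eqref{xr},
$$\omega V=\int_\Gamma X\varphi\,d\nu\le C\,(P+V/L)^{\frac n{n+1}}\,V^{\frac2{n+1}}.$$
Thus $V^{(n-1)/n}\le C(P+V/L)$. Since $V/L\le\varepsilon_0^{1/n}V^{(n-1)/n}$, the last term is absorbed when $\varepsilon_0$ is small. This proves \eqref{isop}.

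In particular $f$ and $h$ are positive and finite almost everywhere. By \eqref{hV}, $d\sigma=f^nh\,dt$ is a finite measure on $(0,\max u)$.

\smallskip\noindent{\it Step 2: The test function.}
Let $\eta\ge0$ be a bounded Borel function on $(0,\max u)$. Put
$$\varphi=(\eta fh)(u)\,|\nabla_gu|$$
where this expression is defined, and $\varphi=0$ elsewhere. The Cauchy--Schwarz inequality and \eqref{hdef} give
$$\int_{\{u=t\}}|\nabla_gu|^{p-1}d\Hn\le\omega\,(f/h)^{\frac{n-1}2}.$$
Hence the coarea formula yields
\begin{equation}\label{phip}
\int_M\varphi^pd\mu_g\le\omega\int\eta^p\,d\sigma.
\end{equation}

Let $(X\varphi)^*$ be the nonincreasing rearrangement of $X\varphi$, and let $m(\rho)=\omega b\rho^{n-1}$. By \eqref{density}, the coarea formula and Theorem \ref{comparison},
\begin{align*}
\int_0^{m(\rho)}(X\varphi)^*&\ge\int_{\Gamma_\rho}X\varphi\,d\nu=\int\eta fh\Big(\int_{\Sigma_t}\chi_\rho\Big)dt\\
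&\ge\omega\int\eta\,\big|\{f\sin\theta+\delta\le\rho\}\big|\,d\sigma.
\end{align*}
Let $F(\rho)=(a^2+\rho^2)^{-n/2}$. We multiply by $-F'(\rho)$ and integrate over $\rho>0$ to obtain
\begin{equation}\label{dual}
\int_0^\infty(X\varphi)^*(m(\rho))\,F(\rho)\,dm(\rho)\ge\omega\int\eta\int_{\S^{n-1}}F(f\sin\theta+\delta)\,dv\,d\sigma.
\end{equation}

\smallskip\noindent{\it Step 3: Proof of \eqref{keyineq}.}
We have $F(\rho+\delta)\ge(1+\delta/a)^{-n}F(\rho)$. We also have
$$\int_{\S^{n-1}}F(f\sin\theta)\,dv=\frac\omega a\,(a^2+f^2)^{-\frac{n-1}2},\qquad\int_0^\infty F^{\frac{n+1}n}dm=\frac{\omega b}{a^2}.$$
The first identity is the formula $\int_{\S^{n-1}}\langle Av,v\rangle^{-n/2}dv=\omega(\det A)^{-1/2}$, applied to $A=\operatorname{diag}(a^2,a^2+f^2,\dots,a^2+f^2)$. The second follows from the substitution $\rho=a\tan x$.

Put $\Xi=(a^2+f^2)^{-(n-1)/2}(1+\delta/a)^{-n}$. We estimate the left side of \eqref{dual} by H\"older's inequality, \eqref{xr} and \eqref{phip}. This gives
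$$\Big(\frac{\omega^2}a\int\eta\,\Xi\,d\sigma\Big)^{n+1}\le\frac{\pi^n}I\Big(\frac{\omega b}{a^2}\Big)^n\Big(\omega\int\eta^pd\sigma\Big)^2.$$
Since $\pi b=\omega I$, this reads
$$\Big(\int\eta\,\Xi\,d\sigma\Big)^{n+1}\le\Big(\frac Ia\Big)^{n-1}\Big(\int\eta^pd\sigma\Big)^2.$$
The choice $\eta=\Xi^{2/(n-1)}$ gives $a\int\Xi^{(n+1)/(n-1)}d\sigma\le I$, which is \eqref{keyineq}. \qed

\section{Proof of the Theorems}

We first deduce Theorem \ref{theorem1} from Theorem \ref{key}. We then apply Theorem \ref{comparison} to the distance function. That second part does not use Theorems \ref{xray} and \ref{key}.

\subsection{Functions supported on sets of small volume}

\begin{thm}\label{local}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $u\in\mathrm{Lip}_c(M)$ be nonnegative, with $\int_M|\nabla_gu|^nd\mu_g\le1$ and $V_0:=\mu_g(\{u>0\})\le\varepsilon\inj(M)^n$. Then
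$$\int_{\{u>0\}}e^{\alpha_nu^{n'}}d\mu_g\le CV_0.$$
In particular there is no restriction on $V_0$ when $\inj(M)=\infty$.
\end{thm}

\begin{proof}
We may assume $V_0>0$. Take $\varepsilon=2^{-n}\varepsilon_0$, and choose $L<\inj(M)$ with $V_0\le\varepsilon_0L^n$, so that Theorem \ref{key} applies. For $0<t<\max u$ let $\tau(t)=\int_0^th$. This is finite by \eqref{hV} and \eqref{isop}.

\smallskip\noindent{\it Step 1: For $0<T<\max u$ we have $\tau(T)\le\frac1n\log\frac{V_0}{V(T)}+C$.}

Put $a_1=V(T)^{1/n}$, $a_2=V_0^{1/n}$ and $k=n(n+1)/(n-1)$. We use \eqref{kappa} and the bound
$$1-(1+x)^{-k}\le\min(1,kx)\le(kx)^{1/2}.$$
Estimating separately the ranges $a<a_1$ and $a>a_2$ and the error caused by $\delta$, we get
$$\int_{a_1}^{a_2}\kappa\Big(\frac fa\Big)\Big(1+\frac\delta a\Big)^{-k}\frac{da}a\ \ge\ I-\frac{a_1}f-\frac{f^n}{V_0}-C\Big(\frac\delta f\Big)^{1/2}.$$
Integrate \eqref{keyineq} over $[a_1,a_2]$ against $da/a$, keeping only the levels $t<T$. By \eqref{hV},
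$$I\,\tau(T)\le I\log\frac{a_2}{a_1}+C\int_0^T\Big[\frac{a_1}f+\frac{f^n}{V_0}+\Big(\frac\delta f\Big)^{1/2}\Big]\frac{|V'|}{f^n}\,dt.$$
By \eqref{isop} and the definition of $\delta$, we have $(\delta/f)^{n-1}\le CV^{1/n}/L$. Since $V$ is monotone, the last integral is at most
$$C\int_{V(T)}^{V_0}\Big[\frac{a_1}{y^{1+1/n}}+\frac1{V_0}+\frac1y\Big(\frac{y^{1/n}}L\Big)^{\frac1{2n-2}}\Big]dy\le C.$$
This proves Step 1.

\smallskip\noindent{\it Step 2: Reduction to Moser's lemma.}

As $\tau'=h>0$ almost everywhere, the inverse $U$ of $\tau$ is locally absolutely continuous. If the range of $\tau$ is bounded, we extend $U$ by the constant $\max u$. By \eqref{hdef} and the coarea formula,
$$\int_0^\infty(U')^n=\int_0^{\max u}h^{1-n}dt=\frac1\omega\int_M|\nabla_gu|^nd\mu_g\le\frac1\omega.$$
Since $\alpha_n^{n-1}=n^{n-1}\omega$, the function $\phi(x)=\alpha_n^{1/n'}U(x/n)$ satisfies the hypotheses of Lemma \ref{moserlemma}.

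By Step 1, $V(U(x/n))\le C_1V_0e^{-x}$ for some $C_1=C_1(n)\ge1$. So the nonincreasing rearrangement of $u$ satisfies $u^*(C_1V_0e^{-x})\le U(x/n)$. Consequently
$$\int_{\{u>0\}}e^{\alpha_nu^{n'}}d\mu_g=\int_0^{V_0}e^{\alpha_n(u^*)^{n'}}\le C_1V_0\int_0^\infty e^{\phi(x)^{n'}-x}dx\le CV_0.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{theorem1}}
A covering argument is not available without a Ricci bound. We cut the function at a level instead, in the manner of Lam and Lu \cite{LL}.

By continuity we may assume that $\int_M(|\nabla_gu|^n+\lambda|u|^n)d\mu_g<1$. Put $V_1=\varepsilon i_0^n$, and let $\ell\ge0$ be the least number with $\mu_g(\{|u|>\ell\})\le V_1$. If $\ell>0$, then $\mu_g(\{|u|\ge\ell\})\ge V_1$. Let $u_1=\min(|u|,\ell)$ and
$$A=\int_M(|\nabla_gu_1|^n+\lambda u_1^n)\,d\mu_g.$$
Then
\begin{equation}\label{Abound}
\Lambda V_1\ell^n\le\Lambda\int_Mu_1^n\,d\mu_g\le A<1.
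\end{equation}
The function $w=(1-A)^{-1/n}(|u|-\ell)_+$ satisfies the hypotheses of Theorem \ref{local}.

Let $N_0=(\Lambda V_1)^{-1/(n-1)}$. On $\{|u|>\ell\}$, \eqref{Abound} and H\"older's inequality give
$$|u|\le(1-A)^{1/n}w+A^{1/n}N_0^{1/n'}\le(w^{n'}+N_0)^{1/n'}.$$
Hence, by Theorem \ref{local},
$$\int_{\{|u|>\ell\}}e^{\alpha_n|u|^{n'}}d\mu_g\le CV_1e^{\alpha_nN_0}.$$
On $\{|u|\le\ell\}$ we have $|u|^{n'}\le N_0$. Since $E_{n-1}(x)\le x^{n-1}e^x$, \eqref{Abound} gives
$$\int_{\{|u|\le\ell\}}E_{n-1}(\alpha_n|u|^{n'})\,d\mu_g\le Ce^{\alpha_nN_0}\int_Mu_1^n\,d\mu_g\le\frac C\Lambda\,e^{\alpha_nN_0}.$$
This proves \eqref{main} for $\beta\le\alpha_n$, with a bound of the required form.

For the optimality, fix $x\in M$ and use Moser's functions
$$u_T=\min\Big(T,\log_+\frac{i_0}{2\,d_g(x,\cdot)}\Big).$$
As $T\to\infty$, we have $\int_M(|\nabla_gu_T|^n+\lambda u_T^n)d\mu_g=\omega T+O(1)$. After normalization, $\beta|u|^{n'}=n\beta T/\alpha_n+O(1)$ on a ball whose volume is comparable to $e^{-nT}$. So the supremum is infinite when $\beta>\alpha_n$. \qed

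\subsection{A monotonicity formula}
Fix $x\in M$, let $r=d_g(x,\cdot)$, and let $R\le\inj(M)/2$ be finite. We apply Theorem \ref{comparison} to $u=-r$. We use either the chords of $\Omega=B(x,R)$, with $t_0=-R$, or, if $\inj(M)=\infty$, the lines of $\Omega=M$, with $t_0=-\infty$. From now on levels are indexed by $r$, so that
$$\Hn(\partial B(x,r))=\omega f(r)^{n-1}.$$
The function $f$ is smooth and positive for $0<r<\inj(M)$, and $f(r)/r\to1$ as $r\to0$. Let $\mathcal E_\rho(r)\ge0$ be the difference between the two sides of \eqref{comp} on $\partial B(x,r)$.

For $y>0$ define
$$q(y)=(n-1)\int_0^1z^{n-2}\Big(1-\sqrt{(1-z^2/y^2)_+}\Big)dz.$$
This function is positive, decreasing and of class $C^1$, and $q(y)\le\min(1,y^{-2})$. Since $\int_0^\infty\big(1-\sqrt{(1-z^2/y^2)_+}\big)dy=\pi z/2$, we have
\begin{equation}\label{q0}
q_0:=\int_0^\infty q(y)\,dy=\frac{(n-1)\pi}{2n}.
\end{equation}
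Extending the integral of $z^{n-2}\sqrt{(1-z^2/y^2)_+}$ to all $z>0$ and using \eqref{wallis}, we get
\begin{equation}\label{tangent}
q(y)\ge1-\frac\pi{2nI}\,y^{n-1},\qquad\text{with equality if and only if }y\le1.
\end{equation}

\begin{thm}\label{monotone}
The function
$$\Phi_R(\rho)=\frac1\rho\int_0^Rq\Big(\frac{f(r)}\rho\Big)dr$$
is nonincreasing on $(0,\infty)$ and tends to $q_0$ as $\rho\to0$. More precisely,
\begin{equation}\label{deficit}
\int_0^R\mathcal E_\rho(r)\,dr\le-2\omega b\,\rho^{n+1}\,\Phi_R'(\rho).
\end{equation}
\end{thm}

\begin{proof}
Let $Q(y)=yq(y)$. By \eqref{cap},
$$1-Q'(y)=(n-1)\int_0^{\min(1,y)}\frac{z^{n-2}dz}{\sqrt{1-z^2/y^2}}=\frac{y^{n-1}}{2b}\,\big|\{v\in\S^{n-1}:y\sin\theta\le1\}\big|.$$
So the right side of \eqref{comp} equals $2\omega b\rho^{n-1}\big(1-Q'(f/\rho)\big)$.

Every geodesic of the family spends a time at most $2R$ in $B(x,R)$. For chords this was noted in Section 2.2, and for lines it follows from the triangle inequality. By \eqref{density},
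\begin{align*}
\int_0^R\Big[\mathcal E_\rho(r)+2\omega b\rho^{n-1}\big(1-Q'(f/\rho)\big)\Big]dr&=\int_{SB(x,R)}\chi_\rho\,dv\\
&\le2R\,\nu(\Gamma_\rho)\le2R\,\omega b\rho^{n-1}.
\end{align*}
Thus $\int_0^R\mathcal E_\rho\,dr\le2\omega b\rho^{n-1}\int_0^RQ'(f/\rho)\,dr$. On the other hand, $\Phi_R(\rho)=\int_0^RQ(f/\rho)f^{-1}dr$, and $Q'$ is bounded and continuous. Hence
$$\Phi_R'(\rho)=-\rho^{-2}\int_0^RQ'(f/\rho)\,dr,$$
which proves \eqref{deficit}.

Finally, $\Phi_R(\rho)=\int_0^{R/\rho}q(f(\rho y)/\rho)\,dy$, and $f(r)/r$ has a positive lower bound on $(0,R]$. Dominated convergence gives $\Phi_R(\rho)\to q_0$ as $\rho\to0$.
\end{proof}

Let $N(y)$ be the Lebesgue measure of the set of radii $r$ of $\Omega$ for which $f(r)\le y$. Let $\Phi=\Phi_R$ in the case of chords, and $\Phi=\lim_{R\to\infty}\Phi_R$ in the case of lines. In both cases $\Phi$ is nonincreasing and $\Phi\le q_0$. Since $\Phi(y)\ge q(1)N(y)/y$, Fubini's theorem gives
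\begin{equation}\label{Nformula}
N(y)\le Cy,\qquad\rho\,\Phi(\rho)=-\int_0^\infty N(\rho y)\,q'(y)\,dy.
\end{equation}
The following Abel inversion shows that $\Phi$ determines $N$.

\begin{lem}\label{abel}
Let $H$ be a measurable function on $(0,\infty)$ such that $H(y)/y$ is bounded. If $\int_0^\infty H(\rho y)q'(y)\,dy=0$ for all $\rho>0$, then $H=0$ almost everywhere.
\end{lem}

\begin{proof}
We have $-q'(y)=(n-1)\int_0^{\min(1,y)}z^ny^{-2}(y^2-z^2)^{-1/2}dz$. After a change of variables, the hypothesis becomes
$$\int_0^\rho z^n\int_z^\infty\frac{H(t)\,dt}{t^2\sqrt{t^2-z^2}}\,dz=0\qquad\text{for all }\rho>0.$$
So the inner integral vanishes for almost every $z$. Multiply it by $z^{-1}(z^2-y^2)^{-1/2}$ and integrate over $z>y$. Since
$$\int_y^t\frac{dz}{z\sqrt{(z^2-y^2)(t^2-z^2)}}=\frac\pi{2yt},$$
we obtain $\int_y^\infty H(t)t^{-3}dt=0$ for all $y>0$. All these integrals converge absolutely, and the lemma follows.
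\end{proof}

The last lemma will settle the equality cases.

\begin{lem}\label{clairaut}
Suppose that for almost every $\rho\in(0,\sup f)$ we have $\mathcal E_\rho(r)=0$ for almost every radius $r$ of $\Omega$, the supremum being taken over these radii. Then $g=dr^2+f(r)^2g_{\S^{n-1}}$ on $\Omega$, and $f$ is increasing.
\end{lem}

\begin{proof}
The function $Z(v)=f(r)\sin\theta$ is continuous on $S(\Omega\setminus\{x\})$. By Theorem \ref{comparison}, for almost every $\rho<\sup f$ the indicator function of $\{Z\le\rho\}$ agrees almost everywhere with the flow invariant function $\chi_\rho$.

Suppose that $Z(v)<Z(v')$ for two vectors tangent to the same geodesic arc in $\Omega$. Choose such a $\rho$ strictly between these two values. The flow then maps a neighbourhood of $v$ on which $\chi_\rho=1$ almost everywhere onto a neighbourhood of $v'$ on which $\chi_\rho=0$ almost everywhere. This is impossible, so $Z$ is constant along geodesics.

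Differentiating $Z^2=f(r)^2(1-\dot r^2)$ along a geodesic, we find $\ddot r=(f'/f)(1-\dot r^2)$ whenever $\dot r\ne0$. By continuity,
$$\Hess r=\frac{f'}f\,(g-dr^2).$$
Writing $g=dr^2+g_r$, this says that $g_r/f^2$ does not depend on $r$. Its limit as $r\to0$ is the round metric.

If $f'$ vanished at some radius of $\Omega$, the corresponding sphere would be totally geodesic. It would then contain geodesics of infinite length, which is impossible. Hence $f'>0$.
\end{proof}

\subsection{Proofs of Theorems \ref{theorem2} and \ref{theorem3}}\

\medskip\noindent{\bf Proof of Theorem \ref{theorem2}.}
We use the chords of $B=B(x,R)$ and put $\rho_0=2R/\pi$. By \eqref{tangent}, Theorem \ref{monotone} and \eqref{q0},
\begin{equation}\label{chain}
R-\frac\pi{2nI}\,\frac{\mu_g(B)}{\omega\rho_0^{n-1}}\le\rho_0\Phi_R(\rho_0)\le\rho_0q_0=\frac{n-1}nR.
\end{equation}
Hence $\mu_g(B)\ge\omega I\rho_0^n$, which is the first estimate by \eqref{wallis}. Next, \eqref{santalo} with $W=1$ gives
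$$\omega\,\mu_g(B)\le2R\,\nu(\Gamma)=\pi\rho_0\,b\,\Hn(\partial B).$$
As $\pi b=\omega I$, we get $\Hn(\partial B)\ge\omega\rho_0^{n-1}$. Moreover, equality in this second estimate implies equality in the first.

The hemisphere gives equality in both. Conversely, suppose that $\mu_g(B)=\omega I\rho_0^n$. Then both inequalities in \eqref{chain} are equalities. The first one gives $f\le\rho_0$, and the second gives $\Phi_R=q_0$ on $(0,\rho_0]$. By \eqref{deficit} and Lemma \ref{clairaut}, $g=dr^2+f(r)^2g_{\S^{n-1}}$ on $B$, with $f$ increasing.

For $\rho\ge\rho_0$, the equality case of \eqref{tangent} expresses $\Phi_R(\rho)$ in terms of $R$ and $\mu_g(B)$ alone. So $\Phi_R$ is the same function for all balls of radius $R$ that realize equality, and in particular it is the same as for the hemisphere. By \eqref{Nformula} and Lemma \ref{abel}, $f$ has the same distribution function on $(0,R)$ as $\rho_0\sin(r/\rho_0)$. Both functions are continuous and increasing, so they coincide. \qed

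\medskip\noindent{\bf Proof of Theorem \ref{theorem3}.}
We use the lines of $M$. Since $\Phi$ is nonincreasing and $0\le\Phi\le q_0$, there is $\Theta\in[0,1]$ such that $\Phi(\rho)\to\Theta q_0$ as $\rho\to\infty$.

Let $R_j\to\infty$ be a sequence that realizes the lower limit in the statement, and put $N_j(y)=N(R_jy)/R_j$. These functions are nondecreasing and bounded by $Cy$. By Helly's theorem we may assume that they converge pointwise to a function $N_\infty$. By \eqref{Nformula} and dominated convergence, for every $\rho>0$,
$$-\int_0^\infty N_\infty(\rho y)\,q'(y)\,dy=\lim_{j\to\infty}\rho\,\Phi(\rho R_j)=\rho\,\Theta q_0.$$
The function $y\mapsto\Theta y$ satisfies the same identity. So $N_\infty(y)=\Theta y$ almost everywhere, by Lemma \ref{abel}.

The set $\{r<R:f(r)>y\}$ has measure at least $(R-N(y))_+$. Therefore
\begin{align*}
\frac{\mu_g(B(x,R_j))}{\omega R_j^n}&=\frac1{R_j^n}\int_0^{R_j}f^{n-1}dr\\
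&\ge(n-1)\int_0^\infty y^{n-2}\big(1-N_j(y)\big)_+dy.
\end{align*}
Fatou's lemma now gives
$$\liminf_{R\to\infty}\frac{n\,\mu_g(B(x,R))}{\omega R^n}\ge\Theta^{1-n}\ge1,$$
where $\Theta^{1-n}=\infty$ if $\Theta=0$.

Suppose that the lower limit equals $1$. Then $\Theta=1$, so $\Phi\equiv q_0$. By \eqref{Nformula} and Lemma \ref{abel}, $N(y)=y$. Moreover, for each $\rho_1>0$,
$$\int_0^{\rho_1}|\Phi_R'(\rho)|\,d\rho=q_0-\Phi_R(\rho_1)\longrightarrow0\qquad\text{as }R\to\infty.$$
By Fatou's lemma, for almost every $\rho$ the lower limit of $|\Phi_R'(\rho)|$ along integers $R\to\infty$ is zero. The set $\Gamma_\rho$ does not depend on $R$, so \eqref{deficit} gives $\int_0^\infty\mathcal E_\rho\,dr=0$ for such $\rho$. By Lemma \ref{clairaut}, $g=dr^2+f(r)^2g_{\S^{n-1}}$ with $f$ increasing. Since $N(y)=y$, we conclude that $f(r)=r$, and $(M,g)$ is isometric to $\R^n$. The converse is clear. \qed

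\end{document}
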